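\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fV}{\mathfrak V}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\D}{\mathfrak D}
\newcommand{\Ug}{\mathcal U(\mathfrak g)}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
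\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Minimal realizations and Goldie fields]
{Minimal Realizations of Quantized Coadjoint Orbits and
the Goldie Fields of Primitive Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the minimal realization problem for the coadjoint orbits of a
complex semisimple Lie algebra $\g$. Every filtered quantization of a
nilpotent orbit of dimension $2n$ embeds in the algebra of scalar
differential operators on a variety of dimension $n$. This covers all the
primitive quotients attached to coadjoint orbits by the orbit method,
including those attached to rigid orbits. For classical $\g$ the variety is
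a torus, so the Goldie field has finite index in a Weyl field.

We then consider arbitrary primitive ideals. Joseph's conjecture that their
Goldie fields are Weyl fields is false, by work of Premet. We prove that it
is always true up to commensurability. We also find a primitive ideal in
type $E_8$ which shows that the conjecture cannot be repaired by allowing
variables to anticommute.
\end{abstract}

\maketitle

{\footnotesize
{\bf Contents}

\S\ref{sec1}. Introduction

\S\ref{sec2}. Even quantizations

\S\ref{sec3}. Splitting off differential operators on a cover

\S\ref{sec4}. Gradings on the slices of a rigid orbit

\S\ref{sec5}. Scalar realizations

\S\ref{sec6}. Matrix realizations

\S\ref{sec7}. A Goldie field in type $E_8$}

\section{Introduction}
\label{sec1}

Let $G$ be a simply-connected complex semisimple group with Lie algebra
$\g$, and let $I$ be a primitive ideal of $\Ug$. The associated variety of
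$I$ is the closure of a nilpotent orbit $\OO$, say of dimension $2n$.
Quantization suggests that $\Ug/I$ should be an algebra of differential
operators in $n$ variables. Fewer variables are impossible, because the
algebra $\D(Y)$ of differential operators on a smooth affine variety $Y$
has Gelfand--Kirillov dimension $2\dim Y$. The \emph{minimal realization
problem} asks whether $n$ variables suffice.

Joseph \cite{Jo1} treated this problem for the smallest orbits; see also
\cite{Gon}, \cite{To}. When the orbit has an invariant polarization, one
uses the big cell of a flag variety, as in Conze's work \cite{Co}. In
general, induction reduces the problem to the birationally rigid orbits. A
non-zero rigid orbit has no invariant polarization, and the realizations
known to us concern particular small orbits.

A birational form of the problem is Joseph's conjecture of 1976; see
\cite[1.2]{Jo2}. Write
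\[\Frac(\Ug/I)=\Mat_\rho(\Delta_I),\]
where $\Delta_I$ is a skew field, the \emph{Goldie field}. The conjecture
says that $\Delta_I$ is the fraction field $\bD_n$ of the Weyl algebra
$\bA_n$. Premet \cite{Pr1} showed, using \cite{Jo2}, that this holds in
type $A$. He also showed that it fails for $\mathfrak{sp}_{2l}$ with
$l\ge3$. This left open how far a Goldie field can be from $\bD_n$.

Losev's orbit method \cite{Lo3} attaches to each coadjoint orbit a filtered
quantization $\A$ of the ring $\C[\OO]$, where $\OO$ is a nilpotent orbit of
the same dimension. The primitive ideal of the orbit is the kernel of the
quantum moment map $\Ug\to\A$. Our first main result, proved in
\S\ref{sec5}, is

\begin{thm}\label{thm:1}
Let $\OO$ be any nilpotent orbit, of dimension $2n$, and let $\A$ be any
filtered quantization of $\C[\OO]$. Then $\A$ embeds in $\D(Y)$ for some
smooth irreducible affine variety $Y$ of dimension $n$.

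If the simple factors of $\g$ are classical, we can take $Y=(\C^*)^n$. In
that case the Goldie field of the kernel of $\Ug\to\A$ is a subfield of
finite index in $\bD_n$.
\end{thm}

The idea comes from Brylinski's paper \cite{Br} on the orbits attached to
Jordan algebras. She uses a Fourier transform to turn a semi-invariant into
an operator of order zero. A square root of it can then be adjoined by
passing to a cover $\widetilde Z$ of the variety on which it is a function,
and the whole algebra lands in $\D(\widetilde Z)$. Her purpose was to
quantize a double cover of the orbit. We use the same move as an inductive
step.

To do this, we change the grading of a quantization by a Hamiltonian torus
until some non-constant elements reach degree zero. These elements commute.
On a cover $Y$ of an open part of their spectrum, the algebra splits as
$\D(Y)$ tensored with a quantization of a smaller cone (Theorem
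\ref{thm:split}). The operators on $Y$ might a priori be twisted by a closed
$2$-form. An anti-automorphism, of the kind which gives parity in \cite{Br},
forces this form to vanish. In \S\ref{sec4} we show that, for a birationally
rigid orbit, a suitable torus exists at every stage.

Localization at a highest root vector, which is a special case of the first
step, appears in \cite{Jo1}, \cite{Pe} and \cite{Liu}. Related constructions
are used for vertex algebras in \cite{BMR}. The variation of Kazhdan
gradings by a torus is studied in \cite{BG}.

For arbitrary primitive ideals we allow matrices. Our second main result,
proved in \S\ref{sec6}, says that Joseph's conjecture is true up to
commensurability.

\begin{thm}\label{thm:2}
Let $I$ be any primitive ideal and put $2n=\GK\Ug/I$. There is a non-zero
$\Delta_I$-$\bD_n$-bimodule which is finite-dimensional on both sides. In
particular each of $\Delta_I$ and $\bD_n$ embeds in a matrix ring over the
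other.
\end{thm}

Both \cite{Jo2} and \cite{Br} use a module which is of finite rank over the
enveloping algebra of an $n$-dimensional subgroup of $G$. We observe that a
general $n$-dimensional subvariety of $G$ serves as well as a subgroup.

The obvious way to repair Joseph's conjecture is to let some of the
variables anticommute. (We recall a proposal to this effect from the end of
\cite{Pr1}.) More generally, let $q_{ij}$, for $1\le i<j\le m$, be $N$th
roots of unity. Consider the algebra $B$ with generators $x_i^{\pm1},h_i$
and relations
\begin{equation}\label{eq:B}
x_ix_j=q_{ij}x_jx_i,\qquad [h_i,x_j]=\delta_{ij}x_j,\qquad [h_i,h_j]=0 .
\end{equation}
We call $\Frac B$ a \emph{twisted Weyl field of level $N$}. Level $1$ gives
$\bD_m$, and level $2$ allows signs. Our third main result, proved in
\S\ref{sec7}, is

\begin{thm}\label{thm:3}
In type $E_8$ there is a primitive ideal whose Goldie field is not
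isomorphic to a subfield of finite index in any twisted Weyl field of level
prime to $3$.
\end{thm}

The proof uses reduction modulo $p$, following Premet \cite{Pr1},
\cite{Pr2}, and the Azumaya algebra studied by Losev and Panin \cite{LP}.

Two refinements of Theorem \ref{thm:1} remain open. We do not know whether
$Y$ can be chosen rational for exceptional $\g$, and we do not know when the
index can be made equal to $1$.

\section{Even quantizations}
\label{sec2}

\subsection{Graded symplectic varieties}
\label{ss2_def}
By a \emph{graded symplectic variety} we mean an irreducible affine variety
$X$ with symplectic singularities \cite{Bea}, together with a grading
$\C[X]=\oplus_{j\ge0}\C[X]_j$ for which the Poisson bracket has degree
$-d<0$. We say $X$ is \emph{conical} if $\C[X]_0=\C$. We use four known
facts.

\begin{itemize}
\item[(S1)] $X$ has finitely many symplectic leaves \cite{Ka}.
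\item[(S2)] A normal variety has symplectic singularities if and only if it
has rational Gorenstein singularities and its smooth locus is symplectic
\cite{Na1}.
\item[(S3)] If $X$ is conical, every Poisson derivation of $\C[X]$ is
Hamiltonian \cite[\S2]{Lo3}.
\item[(S4)] The completion of $X$ at a point is the product of a symplectic
formal disc and a formal Poisson scheme whose bracket vanishes at the closed
point. The second factor is unique up to isomorphism. This is the formal
Weinstein splitting; see \cite{Ka}.
\end{itemize}

\begin{definition}
An \emph{even quantization} of $X$ is a graded $\C[\hbar]$-algebra $R$, free
over $\C[\hbar]$ with $\deg\hbar=d$, such that $R/\hbar R=\C[X]$ and
$\hbar^{-1}[\cdot,\cdot]$ induces the Poisson bracket. It is equipped with a
graded anti-involution $\sigma$ such that $\sigma(\hbar)=-\hbar$ and
$\sigma$ is the identity modulo $\hbar$.
\end{definition}

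The basic example is the Rees algebra $\D_\hbar(Y)$ of $\D(Y)$, with
functions in degree $0$ and vector fields in degree $d$.

\subsection{Derivations and automorphisms}

\begin{lem}\label{lem:der}
Let $R$ be an even quantization of a conical $X$.
\begin{itemize}
\item[\rm(i)] Every $\C[\hbar]$-linear derivation of $R$ of degree $0$ is
$\hbar^{-1}\ad b$ for some $b\in R_d$. The central elements of $R_d$ are the
multiples of $\hbar$.
\item[\rm(ii)] A graded $\C[\hbar]$-linear automorphism which is trivial
modulo $\hbar$ is trivial. Hence $\sigma$ is unique.
\item[\rm(iii)] An action of a torus on $X$ by graded Poisson automorphisms
lifts uniquely to $R$, and the lift commutes with $\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
A derivation of degree $j$ induces a Poisson derivation of $\C[X]$. By (S3)
this has a Hamiltonian of degree $j+d$. If $j\le-d$ the Hamiltonian is
constant, so the derivation is divisible by $\hbar$. Repeating the argument
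shows that it is zero.

If $j=0$, lift the Hamiltonian to $b\in R_d$. Our derivation differs from
$\hbar^{-1}\ad b$ by $\hbar$ times a derivation of degree $-d$, so the two
are equal. Since the Poisson center of $\C[X]$ is $\C$, we get (i).

An automorphism as in (ii) is unipotent on each $R_j$. Its logarithm is
$\hbar$ times a derivation of degree $-d$, and so vanishes.

Thus the algebraic group of graded $\C[\hbar]$-linear automorphisms of $R$
injects into the group of graded Poisson automorphisms of $X$. By (S3) the
map on Lie algebras is onto. So the identity components are isomorphic,
which gives (iii).
\end{proof}

The proof of the first statement of (ii) did not use $\sigma$. So a graded
anti-automorphism which sends $\hbar$ to $-\hbar$ and is trivial modulo
$\hbar$ is automatically an involution.

\subsection{Changing the grading}

\begin{prop}\label{prop:regrade}
Let $R$ be an even quantization of a conical $X$. Let $X_1$ be a conical
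symplectic variety whose completion at the vertex is Poisson isomorphic to
that of $X$. Let $\TT$ be a torus which acts on $X_1$, rescales the bracket
by a character, and contains the $\C^*$ defining the grading of $X_1$.

Then we can identify $X$ with $X_1$, as Poisson varieties, in such a way that
every cocharacter of $\TT$ has a positive multiple which lifts to a
$\sigma$-stable $\Z$-grading of $R$ with $\hbar$ homogeneous.
\end{prop}

\begin{proof}
Identify the two complete local rings. Their automorphisms which rescale the
bracket form a pro-algebraic group. The kernel of its action on the cotangent
space is pro-unipotent, so its maximal tori are conjugate. After changing the
identification, we may therefore assume that $\TT$ and the cocharacter
$\kappa$ defining the grading of $X$ lie in one torus $\TT'$. (Composing with
an element of $\kappa(\C^*)$ keeps the identification Poisson.)

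Both gradings have finite-dimensional pieces, and these pieces are
$\TT'$-stable. So $\C[X]$ and $\C[X_1]$ are both equal to the ring of
$\TT'$-finite vectors. Any cocharacter of $\TT'$ has a positive multiple
$j\kappa+\gamma$, where $\gamma$ preserves the bracket. Now apply Lemma
\ref{lem:der}(iii) to $\gamma$.
\end{proof}

Notice that the algebra $R/(\hbar-1)$ does not depend on the grading.

\section{Splitting off differential operators on a cover}
\label{sec3}

\subsection{Splitting theorem}
Let $R$ be an even quantization of a graded symplectic variety $X$. The ring
$R_0=\C[X]_0$ is a finitely generated commutative domain. Put
$Y_0=\Spec R_0$. This variety is both a quotient of $X$ and the fixed locus
of $\C^*$ in $X$.

\begin{thm}\label{thm:split}
There exist a smooth irreducible affine variety $Y$, an \'etale map
$Y\to Y_0$, a conical symplectic variety $X'$, and an even quantization $R'$
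of $X'$ such that
\begin{equation}\label{eq:split}
\C[Y]\otimes_{R_0}R\;\simeq\;\D_\hbar(Y)\otimes_{\C[\hbar]}R'
\end{equation}
as graded algebras. In particular there is an \'etale Poisson map
$T^*Y\times X'\to X$, and $R/(\hbar-1)$ embeds in
$\D(Y)\otimes R'/(\hbar-1)$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:split}}
\label{ss3_proof}
For $f\in R_0$, the operator $\hbar^{-1}\ad f$ lowers degrees by $d$. So $R$
is a differential bimodule over $R_0$, and such algebras localize in the
\'etale topology \cite[\S1]{BB}. That is, if $Y$ is affine and \'etale over
$Y_0$, then $R_Y=\C[Y]\otimes_{R_0}R$ has a unique algebra structure
extending those of its factors. It quantizes $X_Y=Y\times_{Y_0}X$, and
$\sigma$ extends to it, fixing $\C[Y]$.

\emph{Step 1: momenta.}
By (S1), one leaf $\mathcal L$ contains a dense open subset of $Y_0$. Take a
general point $y$ of this subset, and choose $t_1,\dots,t_k\in R_0$ which are
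local coordinates on $Y_0$ at $y$. The space $T_y^*\mathcal L$ is graded, and
the $dt_j$ form a basis of its degree $0$ part. The bracket pairs this part
perfectly with the part of degree $d$.

So there are $k$ elements of $\C[X]_d$ whose brackets with the $t_j$ form a
matrix over $R_0$ which is invertible at $y$. Let $Y$ be a small affine
neighborhood of $y$. Inverting the matrix and lifting, we get
$p_i\in(R_Y)_d$ with
\begin{equation}\label{eq:pt}
[p_i,t_j]=\hbar\,\delta_{ij}.
\end{equation}

\emph{Step 2: the centralizer.}
Let $C\subseteq R_Y$ be the centralizer of the $t_j$. It is a graded
$\sigma$-stable algebra, and $C_0=\C[Y]$ is central in it.

The derivations $\hbar^{-1}[\cdot,t_j]$ commute and are locally nilpotent.
They act on ordered monomials in the $p_i$ as partial derivatives. So
Taylor's formula gives
\begin{equation}\label{eq:taylor}
R_Y=\bigoplus_{a_1,\dots,a_k\ge0}C\,p_1^{a_1}\cdots p_k^{a_k}.
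\end{equation}
In particular $\C[X_Y]$ is a polynomial ring over $C/\hbar C$. Hence
$C/\hbar C$ is finitely generated, and $C$ is a finitely presented
$\C[Y]$-algebra.

\emph{Step 3: the cover.}
The derivation $\nabla_i=\hbar^{-1}\ad p_i$ preserves $C$, has degree $0$,
and extends $\partial/\partial t_i$. So the graded pieces of $C$ and of
$C/\hbar C$ are coherent modules with connection, and are therefore vector
bundles on $Y$. Let $R'$ be the fiber of $C$ at $y$.

Choose an injective homomorphism $\C[Y]\to\C[[s]]$ centered at $y$. Parallel
transport along this arc identifies the pullback of $C$ with
$\C[[s]]\otimes R'$, as a graded algebra over $\C[[s]][\hbar]$. Now the
graded isomorphisms from $R'$ to the fibers of $C$ form a scheme of finite
type over $Y$. We have just shown that its generic fiber is non-empty, so it
has a point over a finite extension of $\C(Y)$. After replacing $Y$ by a
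connected \'etale cover of an affine open subset, we have
\begin{equation}\label{eq:triv}
C=\C[Y]\otimes R'.
\end{equation}

Put $X'=\Spec R'/\hbar R'$. It is a cone, and
$X_Y\simeq\C^k\times Y\times X'$ as varieties. So $X'$ is normal and
irreducible, with rational Gorenstein singularities. Its smooth locus is the
Hamiltonian reduction of the smooth locus of $X_Y$ by the commuting functions
$t_j$, and so is symplectic. By (S2), $X'$ is a conical symplectic variety.
The involution $\sigma$ descends to $R'$ and makes it an even quantization.

\emph{Step 4: removing the twist.}
In the trivialization \eqref{eq:triv}, the difference
$\nabla_i-\partial/\partial t_i$ is a $\C[Y][\hbar]$-linear derivation of
degree $0$. By Lemma \ref{lem:der}(i) it equals $\hbar^{-1}\ad b_i$ for some
$b_i\in C_d$. Replace $p_i$ by $p_i-b_i$. Then \eqref{eq:pt} still holds, and
$p_i$ commutes with $R'$.

By Lemma \ref{lem:der}(ii), $\sigma$ acts in the same way on all the fibers
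in \eqref{eq:triv}, and so preserves $1\otimes R'$. Hence $\sigma(p_i)$ also
satisfies \eqref{eq:pt} and commutes with $R'$. By averaging, we may assume
$\sigma(p_i)=p_i$.

The element $\hbar^{-1}[p_i,p_j]$ has degree $d$ and commutes with $R'$ and
with all the coordinates. By Lemma \ref{lem:der}(i) it equals
$\hbar\,\om_{ij}$ with $\om_{ij}\in\C[Y]$. But $\sigma$ fixes
$\hbar^{-1}[p_i,p_j]$ and changes the sign of $\hbar\,\om_{ij}$. So the $p_i$
commute, and \eqref{eq:taylor} becomes \eqref{eq:split}.

Finally, $R\to R_Y$ is injective because $R$ is a domain and $Y\to Y_0$ is
flat and dominant. The cokernel is graded, so $\hbar-1$ acts injectively on
it. Therefore the map remains injective modulo $\hbar-1$. \qed

\subsection{Extracting a root}

\begin{cor}\label{cor:root}
Suppose that $R_0=\C[x]$. Suppose also that there is $h\in R_d$ such that
$\hbar^{-1}\ad h$ is diagonalizable with integer eigenvalues and
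$[h,x]=w\hbar x$ with $w>0$. Then in Theorem \textup{\ref{thm:split}} we can
take $Y=\C^*$, with coordinate $t=x^{1/w}$.
\end{cor}

\begin{proof}
We changed $Y$ only in Steps 1 and 3. For Step 1, take $p=t^{-1}h$. For Step
3, grade $C$ by the eigenvalues of $\hbar^{-1}\ad h$. Then $t$ is a central
unit of weight $1$. So \eqref{eq:triv} holds with $R'$ equal to the part of
weight $0$.
\end{proof}

\begin{example}
Let $X=\C^2/\{\pm1\}$ and let $R/(\hbar-1)$ be the even part of the Weyl
algebra $\C[t,\partial_t]$. Grade $R$ by the order of differential operators.
Then $x=t^2$ and $h=\hbar t\partial_t$. The corollary adjoins $\sqrt x$, as
in \cite[\S4.5]{Br}.
\end{example}

\section{Gradings on the slices of a rigid orbit}
\label{sec4}

\subsection{Grading theorem}
\label{ss4_thm}
Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e\in\overline\OO$, and let
$S_e=e+\g^f$ be the Slodowy slice. The linear coordinates on $S_e$ are the
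elements of $\g^e$. In the \emph{Kazhdan grading}, an element of $h$-weight
$j\ge0$ has degree $j+2$, and the bracket has degree $-2$.

Let $Q_e$ be the centralizer of the triple in $G$, and let $T_e$ be a maximal
torus of $Q_e$. The centralizer $\fl$ of $T_e$ in $\g$ is a Levi subalgebra
in which $e$ is distinguished.

By a \emph{slice of $\OO$} we mean the normalization $\Sigma$ of an
irreducible component of some $S_e\cap\overline\OO$. It is a conical
symplectic variety with an action of $\C^*\times T_e$. Since $S_e$ is
transversal to every orbit that it meets, the completion of $\Sigma$ at any
point is the product of a symplectic formal disc and the completion of
another slice of $\OO$ at its vertex.

\begin{thm}\label{thm:grading}
Let $\OO$ be birationally rigid and let $\Sigma$ be a slice of $\OO$ of
positive dimension. Then some cocharacter of $\C^*\times T_e$ makes $\Sigma$
a graded symplectic variety with $\C[\Sigma]_0\ne\C$. If $\g$ is classical,
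we can arrange that $\C[\Sigma]_0=\C[x]$, where $x$ is a vector of non-zero
weight for $T_e$.
\end{thm}

For the proof we may assume that $\g$ is simple, since we can use a multiple
of the Kazhdan grading on the other factors. In type $A$ only the zero orbit
is birationally rigid. The remaining types occupy
\S\ref{ss4_cl}--\S\ref{ss4_ex}.

\subsection{The classical types}
\label{ss4_cl}
Let $\g$ be orthogonal or symplectic. The partition $\lambda$ of a
birationally rigid orbit has no gaps, that is, each of $1,\dots,\lambda_1$ is
a part \cite{Na2}. It follows from \cite{KP} that $\overline\OO$ is normal.
So $\Sigma=S_e\cap\overline\OO$.

Let $m_i$ and $f_i$ be the multiplicities of the part $i$ in the partitions
of $\OO$ and of $e$. The Lie algebra of $Q_e$ has one summand for each $i$,
which is $\mathfrak{sp}(f_i)$ or $\mathfrak{so}(f_i)$ according to the parity
of $i$. We call $i$ \emph{symplectic} or \emph{orthogonal} accordingly. If
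$i$ is symplectic, then $m_i$ and $f_i$ are even.

For $z\in\OO$ put $v_i=\operatorname{rank}z^i-\operatorname{rank}e^i\ge0$.
Then $v_0=0$ and
\begin{equation}\label{eq:v}
v_{i-1}-2v_i+v_{i+1}=m_i-f_i\qquad(i\ge1).
\end{equation}
If $i$ is orthogonal, then $z^i$ and $e^i$ define skew forms, so $v_i$ is
even.

\begin{lem}\label{lem:comb}
There is an index $i$ with $v_i>0$ such that either $i$ is symplectic and
$f_i\ge2$, or $i$ is orthogonal and $f_i\ge4$.
\end{lem}

\begin{proof}
Since $e\notin\OO$, there is a maximal non-empty interval $[a,b]$ on which
$v_i>0$. Summing \eqref{eq:v} gives
\[\sum_{i=a}^b(f_i-m_i)=v_a+v_b>0.\]
On this interval $i<\lambda_1$, so $m_i\ge1$. Suppose the lemma fails. Then
the symplectic terms of the sum are at most $-2$, and the orthogonal terms
are at most $2$. The two kinds alternate. So the sum can be positive only if
$a$ and $b$ are both orthogonal, and then it is at most $2$. But in that case
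$v_a+v_b\ge4$.
\end{proof}

Take $i$ as in the lemma. In the corresponding summand $\mathfrak{sp}(f_i)$
or $\mathfrak{so}(f_i)$, choose a long root vector $e_0$, with coroot
$\gamma$. Then $e+e_0\in S_e$. By the Clebsch--Gordan rule, its partition
comes from that of $e$ by replacing $(i,i)$ with $(i+1,i-1)$. This happens
once in the symplectic case and twice in the orthogonal case. So the rank of
the $i$th power increases by $1$ or $2$ respectively, and the other ranks do
not change. The increase is at most $v_i$, and hence $e+e_0\in\Sigma$.

The weights of $\gamma$ on the standard representation lie in $\{0,\pm1\}$,
so its weights $w$ on $\g^e$ are at most $2$. Give a coordinate of $h$-weight
$j$ and $\gamma$-weight $w$ the new degree $j+2-w\ge0$. The bracket still has
degree $-2$.

Degree $0$ requires $j=0$ and $w=2$. Up to scale there is one such coordinate
$x$, a long root vector of $Q_e$. After replacing $e_0$ by the opposite root
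vector if necessary, we have $x(e+e_0)\ne0=x(e)$. So $\C[\Sigma]_0=\C[x]$ is
a polynomial ring, as required.

\subsection{The exceptional types}
\label{ss4_ex}

\begin{lem}
$T_e$ acts non-trivially on $\Sigma$.
\end{lem}

\begin{proof}
The birationally rigid orbits in the exceptional types are the rigid orbits,
together with $A_2+A_1$ and $A_4+A_1$ in $E_7$, and $A_4+A_1$ and $A_4+2A_1$
in $E_8$ \cite{Fu}. From the list of rigid orbits, the Bala--Carter label of
each of these is a sum of terms
\begin{equation}\label{eq:labels}
A_k\ (k\le5),\qquad \widetilde A_1,\qquad \widetilde A_2,\qquad
D_4(a_1),\qquad D_5(a_1).
\end{equation}

Suppose $T_e$ acts trivially. Then our component of $S_e\cap\overline\OO$
lies in $\fl$. It meets $\OO$ in a dense subset, so $e$ lies in the boundary
of a nilpotent orbit of $\fl$ contained in $\OO$. This orbit has the same
label as $\OO$. So in some simple factor of $\fl$, an orbit whose label is
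built from \eqref{eq:labels} lies strictly above a distinguished orbit. We
check from \cite{CM} that this never happens.

In types $A$, $B_2$ and $B_3$ only the regular orbit is distinguished. In
types $C_3$ and $D_4,\dots,D_7$, the orbits lying strictly above a
distinguished orbit are
\[(6);\quad(7,1);\quad(9,1);\quad(9,3),(11,1);\quad(11,3),(13,1).\]
Their labels are $C_3$, $D_4$, $D_5$, $D_6(a_1)$, $D_6$, $D_7(a_1)$ and
$D_7$, and none of these occurs in \eqref{eq:labels}. For the exceptional
factors it suffices to compare dimensions:
\[
\begin{array}{|l|c|c|c|c|c|}
\hline
&G_2&F_4&E_6&E_7&E_8\\ \hline
\text{largest orbit with label built from \eqref{eq:labels}}
&8&36&64&108&202\\
\text{smallest distinguished orbit}&10&40&66&112&208\\ \hline
\end{array}
\]
This proves the lemma.
\end{proof}

Choose a cocharacter $\gamma$ of $T_e$ which acts non-trivially. Choose
generators of $\C[\Sigma]$ which are homogeneous, of Kazhdan degrees $a_j>0$
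and $\gamma$-weights $w_j$. We may assume that some $w_j$ is positive. Let
$c$ be the least of the numbers $a_j/w_j$ with $w_j>0$. Then all the
$a_j-cw_j$ are non-negative, and at least one is zero. Clearing denominators
gives the required grading. This completes the proof of Theorem
\ref{thm:grading}.

\section{Scalar realizations}
\label{sec5}

\subsection{Induction on slices}

\begin{prop}\label{prop:ind}
Let $\OO$ be birationally rigid. Let $R$ be an even quantization of a conical
symplectic variety $X$. Suppose that the completion of $X$ at the vertex is
Poisson isomorphic to that of $E\times\Sigma$, where $E$ is a symplectic
vector space and $\Sigma$ is a slice of $\OO$.

Then $R/(\hbar-1)$ embeds in $\D(Y)$ for a smooth irreducible affine $Y$ with
$2\dim Y=\dim X$. If $\g$ is classical, $Y$ can be taken to be a torus.
\end{prop}

\begin{proof}
We use induction on $\dim X$. If $X$ is a point there is nothing to prove.
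Otherwise apply Proposition \ref{prop:regrade} with $X_1=E\times\Sigma$ and
$\TT=\C^*\times T_E\times T_e$. Here $T_E$ is a maximal torus of $Sp(E)$, and
$\C^*$ gives the linear functions on $E$ degree $1$.

We now regrade $R$. If $E\ne0$, use $T_E$ to give one Darboux coordinate $x$
degree $0$ and its conjugate degree $2$. If $E=0$, use Theorem
\ref{thm:grading}. After multiplying all degrees by a positive integer, $R$
is an even quantization of a graded symplectic variety with $R_0\ne\C$.

Theorem \ref{thm:split} gives an embedding
\[R/(\hbar-1)\hookrightarrow\D(Y_1)\otimes R'/(\hbar-1)\]
with $\dim Y_1>0$, and an \'etale Poisson map
$T^*Y_1\times X'\to E\times\Sigma$. By (S4) and \S\ref{ss4_thm}, the
completion of $X'$ at the vertex is that of $E'\times\Sigma'$ for a
symplectic vector space $E'$ and a slice $\Sigma'$ of $\OO$. By induction
$R'/(\hbar-1)$ embeds in $\D(Y')$, and we take $Y=Y_1\times Y'$.

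If $\g$ is classical, then in both cases $R_0=\C[x]$, and $x$ has positive
weight for some cocharacter of $T_E\times T_e$. By Lemma \ref{lem:der}, this
cocharacter acts on $R$ through a derivation $\hbar^{-1}\ad h$. We may choose
$h$ homogeneous, of the same degree as $\hbar$, for both the old and the new
grading. So Corollary \ref{cor:root} lets us take $Y_1=\C^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
We use Losev's classification of quantizations; see \cite[\S\S3--5]{Lo3} and
also \cite{LMM}. The orbit $\OO$ is birationally induced from a birationally
rigid orbit $\OO_L$ of a Levi subgroup $L\subseteq P$, where $L=G$ is
allowed. The ring $\C[\OO_L]$ has a unique filtered quantization $\A_L$.
Every filtered quantization $\A$ of $\C[\OO]$ is the algebra of global
sections of a sheaf on $G/P$, obtained from $\A_L$ by parabolic induction
with some twist. Restriction to the big cell $U$ gives an embedding
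\[\A\hookrightarrow\D(U)\otimes\A_L,\qquad
\dim\OO=2\dim U+\dim\OO_L .\]

Let $R$ be the Rees algebra of $\A_L$. Its opposite algebra, with $\hbar$
replaced by $-\hbar$, is again a graded quantization of $\C[\OO_L]$. By
uniqueness the two are isomorphic, and so $R$ is even. The variety
$\Spec\C[\OO_L]$ is the slice of $\OO_L$ at $e=0$. So Proposition
\ref{prop:ind} embeds $\A_L$ in $\D(Y_L)$ with $2\dim Y_L=\dim\OO_L$. We take
$Y$ to be the product of $Y_L$ with the coordinate torus in the affine space
$U$. If $\g$ is classical, then so is $L$, and $Y$ is a torus.

It remains to prove that the index is finite. Let $A$ be the image of $\Ug$
in $\D(Y)$. Both $A$ and $\D(Y)$ have Hilbert polynomials of degree $2n$.
Comparing leading coefficients bounds the rank of a free left $A$-submodule
of $\D(Y)$. So $(\Frac A)\,\D(Y)$ is finite-dimensional over $\Frac A$.
Non-zero elements of $\D(Y)$ act on this space injectively, by right
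multiplication, and hence bijectively. So it is all of $\Frac\D(Y)$. \qed

\begin{remark}
Setting $\hbar=0$ throughout gives a dominant Poisson map
$T^*Y\to\overline\OO$ between varieties of the same dimension. Thus every
nilpotent orbit acquires an algebraic polarization of cotangent type on a
finite cover of a dense open subset.
\end{remark}

\section{Matrix realizations}
\label{sec6}

\subsection{The operators $\nabla_i$ and $\pi^x$}
Now let $I$ be any primitive ideal and put $A=\Ug/I$. By theorems of Duflo
and Joseph (see \cite{Ja}), $I$ is the annihilator of a simple highest weight
module $M$, and $\GK A=2n$ where $n=\GK M$. Fix a good filtration of $M$, so
that $\dim M_j\sim r\,j^n/n!$ for a positive integer $r$.

The support $\mathcal V\subseteq\g^*$ of $\gr M$ is a cone of dimension $n$.
The nilpotent cone is irreducible and spans $\g$. So we can choose, one at a
time, nilpotent elements $x_1,\dots,x_n$ whose only common zero on
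$\mathcal V$ is the origin. Define polynomial maps $y:\C^n\to G$ and
$\theta_i:\C^n\to\g$ by
\[y(t)=\exp(t_1x_1)\cdots\exp(t_nx_n),\qquad
y^{-1}dy=\textstyle\sum_i\theta_i\,dt_i .\]
Then $\theta_i(0)=x_i$. On $\M=\C[t_1,\dots,t_n]\otimes M$ we define
\begin{equation}\label{eq:ops}
\nabla_i=\frac{\partial}{\partial t_i}+\theta_i,\qquad
\pi^x=\Ad(y^{-1})x\quad(x\in\g).
\end{equation}

The $\nabla_i$ commute by the Maurer--Cartan equation. So the $t_i$ and
$\nabla_i$ define an action of $\bA_n$. The $\pi^x$ define an action of $A$,
since $I$ is $G$-stable. The two actions commute, because
$\partial\pi^x/\partial t_i=-[\theta_i,\pi^x]$.

\begin{lem}\label{lem:simple}
$\M$ is a simple $\bA_n\otimes A$-module, and it is faithful over $A$.
\end{lem}

\begin{proof}
The $t_i$ and $\pi^x$ generate $\C[t]\otimes A$. Since $M$ is simple and
$\End_AM=\C$, a submodule has the form $\mathfrak a\otimes M$ for an ideal
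$\mathfrak a\subseteq\C[t]$. Stability under the $\nabla_i$ makes
$\mathfrak a$ stable under differentiation, so $\mathfrak a$ is $0$ or
$\C[t]$. Faithfulness follows by setting $t=0$.
\end{proof}

\begin{lem}\label{lem:rank}
The space $\cN=\bD_n\otimes_{\bA_n}\M$ has dimension $r$ over $\bD_n$.
\end{lem}

\begin{proof}
The set of $t$ for which the $\theta_i(t)$ have no common zero on the
projectivization of $\mathcal V$ is open, and it contains $0$. Hence
$\C(t)\otimes\gr M$ is finitely generated over
$\C(t)[\theta_1,\dots,\theta_n]$. This says that the spaces
$\C(t)\otimes M_j$ form a good filtration over the ring of differential
operators with coefficients in $\C(t)$. Their dimensions over $\C(t)$ are
asymptotic to $r\,j^n/n!$, so the rank is $r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
By the two lemmas, $\M$ embeds in $\cN$, and $\cN$ is a simple
$\bD_n\otimes A$-module.

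The vectors of $\cN$ killed by a regular element of $A$ form a submodule. If
this were all of $\cN$, the Ore condition would give one regular element
killing a $\bD_n$-basis, and hence killing $\cN$. This contradicts
faithfulness. So regular elements act injectively, and therefore bijectively.
Thus $\cN$ is a module over $\Frac A=\Mat_\rho(\Delta_I)$.

Next put $\M_j=\C[t]_{\le j}\otimes M_j$. Then $\dim\M_j=O(j^{2n})$, and
there is a constant $c$ such that $\pi^x\M_j\subseteq\M_{j+c}$ for all $x$
and $j$. Since $A$ has a Hilbert polynomial of degree $2n$, the free
$A$-submodules of $\M$ have bounded rank. So $(\Frac A)\M$ has finite length
over $\Frac A$. The non-zero elements of $\bA_n$ act on it injectively, and
hence bijectively. Therefore $(\Frac A)\M=\cN$.

Let $\epsilon$ be a primitive idempotent of $\Frac A$. Then $\epsilon\cN$ is
finite-dimensional over each of the commuting skew fields $\Delta_I$ and
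$\bD_n$. Since $\bD_n$ is isomorphic to its opposite, this is the required
bimodule. \qed

\begin{remark}
The proof embeds $\Ug/I$ in $\Mat_r(\bD_n)$, where $r$ is the Bernstein
degree of $M$. If the $x_i$ span an abelian nilradical, then $\theta_i=x_i$,
and \eqref{eq:ops} is a matrix version of the model in \cite[\S4]{Br}.
\end{remark}

\section{A Goldie field in type $E_8$}
\label{sec7}

\subsection{Facts about $W$-algebras}
\label{ss7_W}
Let $\mathcal W$ be the finite $W$-algebra attached to $e$. It contains the
Lie algebra of $Q_e$. We write $L(\mu)$ for the simple highest weight module
with parameter $\mu$, normalized so that the Weyl group acts linearly on
parameters. We need the following results.

\begin{itemize}
\item[(W1)] \cite{Lo1}, \cite{LP}. Suppose $I$ has associated variety
$\overline\OO$, with $e\in\OO$. Then $I$ corresponds to one $Q_e$-orbit
$\{V_i\}$ of finite-dimensional simple $\mathcal W$-modules. There is a good
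$G$-stable algebra filtration on $A=\Ug/I$ for which the restriction of
$\gr A$ to $\OO$ is the homogeneous bundle of algebras with fiber
$\oplus_i\End V_i$. (Under Losev's functors it corresponds to the trivial
filtration of $\oplus_i\End V_i$.) The Lie algebra of $Q_e$ acts on the fiber
by commutators.

\item[(W2)] \cite{BGK}, \cite[\S5.1]{Lo2}. Let $e$ be distinguished in a
standard Levi subalgebra $\fl$. Suppose that the associated variety of
$\Ann L_\fl(\mu)$ is the closure of the orbit of $e$ in $\fl$. Then the
associated variety of $\Ann L(\mu)$ contains $G\cdot e$. If the dimensions
agree, then $\Ann L(\mu)$ corresponds to a finite-dimensional simple
$\mathcal W$-module $V$. One weight of the center of $\fl$ on $V$ is the
restriction of $\mu-\delta$, where $2\delta$ lies in the root lattice.

\item[(W3)] \cite{Lu}, \cite{BXX}. If $\mu_-$ is regular and antidominant and
$w$ lies in its integral Weyl group, then $\GK L(w\mu_-)=|\Phi^+|-a(w)$. Here
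$\Phi$ is the root system of $\g$ and $a$ is Lusztig's function for the
integral Weyl group.
\end{itemize}

Recall that $a$ is additive over irreducible factors. Consider an irreducible
simply-laced factor with $\nu$ positive roots, Coxeter number $\mathsf h$ and
longest element $w_0$. Then $a(w_0)=\nu$, and $a(sw_0)=\nu-\mathsf h+1$ for
each simple reflection $s$.

\subsection{The ideal}
Let $\g$ have type $E_8$, with simple roots $\al_i$ and fundamental weights
$\om_i$ in Bourbaki's numbering. Put
\[\mu_0=\tfrac13(\om_1+\om_3+\om_5+\om_7+\om_8)+\om_2+\om_4+\om_6,\qquad
\mu=s_{\al_2}\mu_0,\]
and let $I=\Ann L(\mu)$.

\begin{prop}\label{prop:E8}
The orbit of $I$ is $\OO=D_4(a_1)+A_2$. The identity component $Q_e^\circ$ is
$PGL_3$, and the center of $SL_3$ acts on $V$ by a non-trivial character.
\end{prop}

\begin{proof}
The roots $\al_2,\al_4,\al_6$ are integral for $\mu_0$, and so are
\begin{gather*}
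\be_1=\al_1+\al_3+\al_4+\al_5,\qquad
\be_2=\al_3+\al_4+\al_5+\al_6+\al_7,\\
\be_3=\al_5+\al_6+\al_7+\al_8,\qquad
\be_4=\al_2+\al_3+2\al_4+2\al_5+\al_6,\\
\be_5=\al_1+\al_2+2\al_3+2\al_4+\al_5+\al_6+\al_7+\al_8 .
\end{gather*}
The chain $\al_6,\be_1,\al_2,\al_4,\be_3$, with $\be_2$ attached to $\al_2$,
is a diagram of type $E_6$. The pair $\be_4,\be_5$ is of type $A_2$ and is
orthogonal to it. Since $E_6+A_2$ is a maximal subsystem and $\al_1$ is not
integral, these eight roots form the base of the integral root system.

The weight $\mu_0$ is regular and dominant. So (W3) gives
\[\GK L(\mu)=120-(25+3)=92 .\]

Let $\fl$ have simple roots $\al_2,\al_3,\al_4,\al_5,\al_7,\al_8$, so that it
is of type $D_4+A_2$. Its integral roots form the system of type $A_2$
spanned by $\al_2$ and $\al_4$. By (W3), the two tensor factors of
$L_\fl(\mu)$ have Gelfand--Kirillov dimensions $12-1=11$ and $3$. So the
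orbit of $\Ann L_\fl(\mu)$ is subregular in $D_4$ and regular in $A_2$. It is
distinguished, and it generates the $G$-orbit $D_4(a_1)+A_2$. This orbit has
dimension $184=2\cdot92$, so (W2) applies.

The group $Q_e^\circ$ has type $A_2$ \cite[\S13.1]{Ca}. So $V$ is an
$SL_3$-module. The center of $SL_3$ commutes with $\mathcal W$, and hence
acts by a character.

Now $\om_1$, viewed as a cocharacter, lies in $T_e$. Its products with
$\om_1,\om_3,\om_5,\om_7,\om_8$ are $4,7,8,4,2$. So
$(\mu,\om_1)\in\frac{25}3+\Z$. By (W2), $\om_1$ has an eigenvalue on $V$ in
$\frac{25}3+\frac12\Z$, and this set contains no integer. Thus the action of
$SL_3$ on $V$ does not factor through $Q_e^\circ$. The result follows.
\end{proof}

\subsection{Reduction modulo $p$}
Give $A=\Ug/I$ the filtration of (W1). By generic freeness, we can spread out
$A$, its filtration, and the description of $\gr A$ in (W1) and Proposition
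\ref{prop:E8} over a finitely generated subring $\Lambda\subset\C$. We will
enlarge $\Lambda$ when necessary. Fix a homomorphism from $\Lambda$ to an
algebraically closed field $k$ of large characteristic $p$.

Then $\gr A_k$ is supported on the closure of $\OO_k$. At the generic point
it is a simple algebra $\fA$ of degree $v=\dim V$. The center $E$ of $\fA$ is
the function field of a finite cover of $\OO_k$. Let $\iota$ be the index of
$\fA$.

\begin{lem}\label{lem:index}
$\iota$ is divisible by $3$.
\end{lem}

\begin{proof}
We work over $k$. Pull back to $G/Q_e^\circ$, where $\fA$ becomes the generic
fiber of the homogeneous Azumaya algebra with fiber $\End V$. Its Brauer
class is killed by $3$, since $V^{\otimes3}$ is a $PGL_3$-module. If
$3\nmid\iota$, then the class vanishes at the generic point. Since
$G/Q_e^\circ$ is smooth, the class is then zero.

So the algebra is $\End\mathcal E$ for a vector bundle $\mathcal E$. Since
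$\operatorname{Pic}G=0$, the pullback of $\mathcal E$ to $G$ is the trivial
bundle with fiber $V$. It carries two $SL_3$-equivariant structures. One
comes from $V$, and the other comes from $\mathcal E$ and factors through
$PGL_3$. They agree on endomorphisms, so they differ by an invertible
function on $SL_3\times G$. Such a function is constant, and so they are
equal. This contradicts Proposition \ref{prop:E8}.
\end{proof}

\begin{lem}\label{lem:deg}
Let $\bar A$ be a prime quotient of $A_k$ of dimension $\dim\OO$. Write
$\Frac\bar A=\Mat_{\bar\rho}(\bar\Delta)$, where $\bar\Delta$ is a division
algebra. Then $3$ divides the degree of $\bar\Delta$.
\end{lem}

\begin{proof}
The algebra $A_k$ is finite over the $p$-center, whose associated graded ring
is the ring of $p$th powers in $S(\g_k)$. Let $P$ be a finitely generated
module over the image of the $p$-center in $A_k$. Choose a good filtration,
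and let $\ell(P)$ be the length of $\gr P$ at the generic point of $\OO_k$.
The function $\ell$ is independent of the filtration and additive. It
vanishes exactly on the modules of dimension less than $\dim\OO$.

Put $E_0=k(\OO_k)^p$. Since $\ell(\bar A)>0$ and $\fA$ is simple, the generic
fiber of $\gr\bar A$ is all of $\fA$. So
\[\ell(\bar A)=v^2\,[E:E_0].\]

For an $\bar A$-module $P$, the generic fiber of $\gr P$ is an $\fA$-module.
So $\ell(P)$ is a multiple of $v\iota\,[E:E_0]$. Now $\bar A$ contains a
direct sum of $\bar\rho$ copies of a uniform left ideal, with torsion
quotient. Hence $\bar\rho\,\iota$ divides $v$. (This is the modular analogue
of the bound in \cite{LP}.)

Let $Z$ be the center of $\bar A$, with the induced filtration. The generic
fiber of $\gr Z$ is a field $E'$ with $E_0\subseteq E'\subseteq E$, and
$\ell(Z)=[E':E_0]$. The rank of $\bar A$ over $Z$ is
$(\bar\rho\deg\bar\Delta)^2$. Comparing the values of $\ell$ gives
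\[(\bar\rho\deg\bar\Delta)^2=v^2\,[E:E'].\]
So $v$ divides $\bar\rho\deg\bar\Delta$. Therefore $\iota$ divides
$\deg\bar\Delta$, and we apply Lemma \ref{lem:index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Let $B$ be the algebra \eqref{eq:B}, with $3\nmid N$, and put $F=\Frac B$.
Suppose that $\Delta_I\subseteq F$, and that $b_1=1,\dots,b_u$ is a basis of
$F$ as a left $\Delta_I$-space. (The argument for a right basis is
symmetric.) Then $A\subseteq\Mat_\rho(F)$. By Theorem \ref{thm:2} we also
have a homomorphism $\bA_n\to\Mat_s(F)$ for some $s$, where $n=92$.

Choose a valuation ring of $\C$ which contains $\Lambda$ and whose residue
field $k$ has characteristic $p>\max(s,N,3)$. The algebra $B_k$ is a domain.
So the valuation extends coefficientwise to $B$, and then to $F$. Let
$\fV\subset F$ be its valuation ring. The residue skew field is
$F_k=\Frac B_k$. Any given finite subset of $F$ lies in $\fV$ once $\Lambda$
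is large enough. So we may assume the following.

\begin{itemize}
\item[(a)] The $b_j$ lie in $\fV$. The images of $A_\Lambda$, and of the
generators of $\bA_n$, are matrices over $\fV$.
\item[(b)] Consider the matrix units of $\Mat_\rho(\Delta_I)$, together with
the coefficients in $\Delta_I$ of the products $b_jx_i^{\pm1}$ and $b_jh_i$
in our basis. Each of these elements has the form $a^{-1}a'$, with
$a,a'\in A_\Lambda$ and $a\in GL_\rho(\fV)$.
\end{itemize}

The algebra $B_k$ is free of rank $(Np^2)^m$ over the central subalgebra
generated by the $x_i^{\pm Np}$ and the $h_i^p-h_i$. So the center of $F_k$
has transcendence degree $2m$. Moreover $\deg F_k$ is prime to $3$ and is not
divisible by $p^{m+1}$.

By (a), the Weyl algebra in $n$ variables has a module of dimension
$s\deg F_k$ over a field of characteristic $p$. The dimension of such a
module is divisible by $p^n$. Hence $m\ge n$.

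Let $\bar A$ be the image of $A_k$ in $\Mat_\rho(F_k)$. By (b), the image of
the $p$-center commutes with the matrix units. So it is a commutative subring
of $F_k$. Let $K\subseteq F_k$ be its fraction field. Then $K\bar A$ is a
finite-dimensional $K$-algebra, and so it contains the inverse of each of its
elements which is invertible in $\Mat_\rho(F_k)$. Thus it contains the
reductions of all the elements in (b). It follows that
\[K\bar A=\Mat_\rho(\bar\Delta)\]
for a division subring $\bar\Delta\subseteq F_k$, and that $\bar A$ is prime.

The left $\bar\Delta$-span of the reductions of the $b_j$ contains $1$ and is
stable under right multiplication by $B_k$. Being finite-dimensional, it is
all of $F_k$. So $F_k$ is finite over $K$, and $K$ has transcendence degree
$2m\ge2n$. Hence $\bar A$ has dimension $2n=\dim\OO$.

By Lemma \ref{lem:deg}, $3$ divides $\deg\bar\Delta$. But the degree of a
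division subring of $F_k$ divides $\deg F_k$, which is prime to $3$. This
contradiction proves the theorem. \qed

\end{document}
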